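\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\begin{document}
\title{Finite Time Singularities of the K\"ahler-Ricci Flow on Surfaces of Bounded Geometry are Uniformly of Type I}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

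\begin{abstract}
We prove an a priori Type I estimate for the K\"ahler-Ricci flow on complete K\"ahler surfaces, compact or not. The constant at a point depends only on an upper bound for the existence time and on the initial curvature and injectivity radius in a ball of definite size. We also find the exact asymptotic Type I constant when the flow does not become extinct, and show that one orbifold point can produce a collapsing singularity of Type II.
\end{abstract}
\tableofcontents

\section{Introduction}

Hamilton's Ricci flow \cite{Ham} preserves the K\"ahler condition. We study the resulting equation
\[
\frac{\partial}{\partial t}\omega(t)=-\Ric(\omega(t))
\]
on a connected complex surface $M$, which need not be compact. By a \emph{flow} we always mean a solution on a surface whose metrics $g(t)$ are complete and have bounded curvature on compact time intervals. A flow on $[0,T)$, $T<\infty$, is of Type I if
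\begin{equation}\label{typeI}
\sup_M|\Rm(g(t))|\le\frac{C}{T-t}.
\end{equation}
Under this bound, blow-ups at a singular point are nonflat shrinkers \cite{Nab,EMT}. There are three noncompact nonflat K\"ahler-Ricci shrinker surfaces \cite{LW}: the cylinder $\PP^1\times\C$, the FIK shrinker on $\Bl_0\C^2$ \cite{FIK}, and the BCCD shrinker on $\Bl_p(\PP^1\times\C)$ \cite{BCCD}.

For compact $M$, the bound \eqref{typeI} is now known in each of the three possible cases.

(1) Extinction: $M$ is a del Pezzo surface and $[\omega(t)]=2\pi(T-t)c_1(M)$. We call such a flow \emph{extinct at $T$}. The metrics $(T-t)^{-1}g(t)$ converge in the smooth Cheeger--Gromov sense to the unique shrinker on $M$ \cite{Tian,WZ,TZhu,CW}.

(2) Noncollapsing: the volume stays positive. Here \eqref{typeI} is due to Conlon--Hallgren--Ma \cite{CHM}.

(3) Collapsing onto a curve. Regular fibers were treated in \cite{XZ1,JS}. The general case was proved independently by Xu--Zhang \cite{XZ2} and by Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ}.

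These theorems concern one flow on one compact surface. Their proofs start from the contraction defined by the limiting class, and they do not say how $C$ depends on the flow. On a noncompact surface no contraction is given in advance, and the curvature may blow up only at spatial infinity. Our main theorem removes compactness and turns \eqref{typeI} into a local a priori estimate. The time $T$ need not be maximal.

\begin{theorem}\label{main}
For every $\Lambda\ge1$ there are $R,C<\infty$ with the following property. Let $(M,g(t))_{t\in[0,T)}$ be a flow with $T\le\Lambda$, let $x\in M$, and suppose that
\begin{equation}\label{initial}
|\Rm(g(0))|\le\Lambda,\qquad \operatorname{inj}_{g(0)}\ge\Lambda^{-1}
\end{equation}
on $B_{g(0)}(x,R)$. Then $|\Rm|(x,t)\le C/(T-t)$ for all $t\in[0,T)$.
\end{theorem}

A complete metric has \emph{bounded geometry} if \eqref{initial} holds everywhere for some $\Lambda$. Thus every finite time singularity arising from a K\"ahler surface of bounded geometry is of Type I. To our knowledge, the uniformity of $C$ is new even for compact surfaces.

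Let $\K(\Lambda)$ be the class of flows on $[0,T)$, $T\le\Lambda$, satisfying \eqref{initial} on all of $M$. A \emph{test curve} is a smooth compact rational curve $E\subset M$ with $E^2\in\{-1,0,1\}$. We write $|E|_t=\int_E\omega(t)$. The next theorem locates the regions of large curvature.

\begin{theorem}\label{pointwise}
There are an absolute constant $C_*$ and constants $C(\Lambda)$ such that every flow in $\K(\Lambda)$ satisfies
\begin{equation}\label{eq:pointwise}
|\Rm|(x,t)\le C(\Lambda)\Big(1+\sup_{E\ \mathrm{test}}\frac1{|E|_t+d_{g(t)}(x,E)^2}\Big),
\end{equation}
where an empty supremum is $0$. Unless $M$ is a del Pezzo surface, it also satisfies
\begin{equation}\label{eq:absolute}
\sup_M|\Rm(g(t))|\le\max\Big\{\frac{C_*}{T-t},\,C(\Lambda)\Big\}.
\end{equation}
\end{theorem}

Some exception in \eqref{eq:absolute} is necessary, since K\"ahler-Einstein cubic surfaces can degenerate to orbifolds \cite{OSS}. For a single flow we obtain the optimal constant. Call a compact curve $E$ \emph{null} if $|E|_T:=\lim_{t\nearrow T}|E|_t=0$, and normalize shrinkers $(X,h,f)$ by $\Ric+\nabla^2f=h$.

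\begin{corollary}\label{sharp}
Suppose that $g(0)$ has bounded geometry, that the curvature blows up at $T<\infty$, and that the flow is not extinct at $T$. Then
\[
\lim_{t\nearrow T}(T-t)\sup_M|\Rm(g(t))|=\sup_X|\Rm(h)|,
\]
where $X$ is
\begin{enumerate}
\item the FIK shrinker, if there is no null test curve of square zero;
\item the cylinder, if there is such a curve but no null $(-1)$-curve;
\item the BCCD shrinker, if there are null curves of both kinds.
\end{enumerate}
\end{corollary}

The injectivity radius cannot be omitted from Theorem \ref{main}. Complete solutions of finite area on $\C$ can have curvature of order $(T-t)^{-2}$ \cite{DH}, and so can their products with $\C$. One might still hope to allow quotient singularities, as the minimal model program does. This fails already in the compact collapsing case.

\begin{theorem}\label{orbifold}
There are a compact K\"ahler orbifold surface with a single singular point, of type $\frac18(1,3)$, and a K\"ahler class on it, such that every K\"ahler-Ricci flow starting in this class collapses onto a curve in finite time and violates \eqref{typeI}.
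\end{theorem}

\paragraph{Outline of the proof.}
We first show that tangent shrinkers are smooth, and then deduce the estimates by compactness arguments. The constants $R$, $C$ and $C_*$ are therefore not explicit.

In Section 3 we consider one noncompact flow. Either $M$ is ruled by null curves, or the tangent shrinker has decaying curvature and produces compact strictly pseudoconvex domains in $M$. In both cases the singularity concentrates near a set that embeds in $\Bl_p(\PP^1\times\PP^1)$. To exclude an orbifold point we glue in its minimal resolution and compare Chern numbers, an idea taken from \cite[Section 3.2]{XZ2}. We glue symplectically, as in work on rational blow-ups \cite{Kho,BLW,AH}. McDuff's theorem then replaces the Fano fibration and the trace computation of \cite{CHM,XZ2,CCHZ}.

In Section 4 we pass from one flow to sequences of flows. We use the observation of \cite{CCHZ} that the smooth noncompact models have density above $1/2$, while orbifold points force density at most $1/2$. Smooth models below the Type I scale are excluded by the areas of their rational curves; related arguments appear in \cite{BCCD,XZ2,LZ,Flu}. Limits that become extinct need a second blow-up. The results (1)--(3) are used when a limit is compact. Section 5 proves Theorem \ref{orbifold}.

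\section{Preliminaries}
\subsection{Rational curves and $\PP^1$-fibrations}

A compact curve satisfies $|E|_t=|E|_T+2\pi(T-t)\,c_1\cdot E$. Hence $c_1\cdot E\ge1$ for a null curve. A test curve has $c_1\cdot E=E^2+2\in\{1,2,3\}$, so
\begin{equation}\label{area}
a(t):=\inf_{E\ \mathrm{test}}|E|_t\ge2\pi(T-t),
\end{equation}
and $a(t)\in(0,\infty]$ is nonincreasing. We use three standard facts.

\begin{itemize}
\item[(P)] Test curves persist. If $J_i\to J$ smoothly near a test curve $E$, then $E$ is a smooth limit of embedded $J_i$-holomorphic spheres. This follows from $H^1(E,N_E)=0$ and the implicit function theorem; cf.\ \cite{Kod,CCD}.
\item[(D)] In bounded geometry, connected compact curves of bounded area have bounded diameter, by the monotonicity formula.
\item[(E)] If $M$ is compact and its volume is $O((T-t_i)^2)$ along some $t_i\nearrow T$, then the flow is extinct at $T$. Indeed, the limiting class $\alpha$ satisfies $\alpha^2=\alpha\cdot c_1=0<c_1^2$, so $\alpha=0$ by the Hodge index theorem.
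\end{itemize}

\begin{lemma}\label{ruling}
Let $g\in\K(\Lambda)$ with $M$ noncompact, and let $F$ be a test curve with $F^2=0$. Then all such curves are homologous. If $F$ is null, it is a fiber of a proper holomorphic map $p:M\to\Sigma$ onto an open Riemann surface, and over small disks $D$ this map is the projection of $D\times\PP^1$ or of $\Bl_{\mathrm{pt}}(D\times\PP^1)$.
\end{lemma}
\begin{proof}
The deformations of $F$ fill a neighborhood $D\times\PP^1$. Let $\mathcal Z$ be the irreducible component of the Barlet space \cite{BM} containing them. Its members are connected cycles homologous to $F$, so they have bounded diameter by (D). By Bishop's compactness theorem, the incidence variety of $\mathcal Z$ is proper over $M$. Its image is analytic and has interior points, so it equals $M$.

Every compact curve $E$ satisfies $E\cdot F=0$. Otherwise $E$ would meet every member of $\mathcal Z$, and $M$ would be bounded. Let $F'$ be a test curve of square zero, and let $Z\in\mathcal Z$ meet $F'$. Since $F'\cdot Z=0$ and $Z$ is connected, $Z=mF'$. Evaluating $c_1$ gives $m=1$.

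If $F$ is null, so is every component of every $Z\in\mathcal Z$. Since $c_1\cdot Z=2$, there are at most two components, counted with multiplicity. Each is orthogonal to $Z$. Adjunction shows that $Z$ is a test curve of square zero, or two $(-1)$-curves meeting once transversely. Contracting one curve in the second case, we obtain the stated neighborhoods. Members of $\mathcal Z$ are equal or disjoint, so these local fibrations define $p$.
\end{proof}

\subsection{Compactness of Ricci flow}

We use Bamler's theory \cite{Bam1,Bam2,Bam3}. It holds for complete flows with bounded curvature on compact time intervals by \cite[Appendix A]{Bam4}. Cheeger--Gromov convergence always includes the complex structures.

\subsubsection{Heat kernels and entropy}

Put $\Box=\partial_t-\frac12\Delta_{g(t)}$. Write the conjugate heat kernel based at $(x,t)$ as $d\nu_{x,t;s}=(2\pi\tau)^{-2}e^{-f}dg(s)$, where $\tau=t-s$. The Nash entropy $\N_{x,t}(\tau)=\int f\,d\nu_{x,t;s}-2$ is nonpositive and nonincreasing in $\tau$. Let $r(x,t)$ be the supremum of those $r$ for which the flow is defined and $|\Rm|\le r^{-2}$ on $B_{g(t)}(x,r)\times[t-r^2,t]$.

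\begin{itemize}
\item[(H1)] The $W_1$-distance between two conjugate heat flows is nondecreasing in time. We have the variance bound $\iint d_{g(s)}^2\,d\nu_{x,t;s}\,d\nu_{x,t;s}\le H\tau$, with $H$ absolute. So there is a \emph{center} $z$, with $\int d_{g(s)}(z,\cdot)^2d\nu_{x,t;s}\le H\tau$, and $\nu_{x,t;s}(M\setminus B(z,\rho))\le Ce^{-\rho^2/(C\tau)}$ \cite[Sections 2--3]{Bam1}.
\item[(H2)] If $\Box v=0$ on $[s,t]$ and $0<v<1$ after time $s$, then $\Phi^{-1}(v(\cdot,t))$ is $C\tau^{-1/2}$-Lipschitz, where $\Phi$ is the Gaussian distribution function \cite[Theorem 4.1]{Bam1}.
\item[(H3)] There is $\varepsilon_0>0$ such that $\N_{x,t}(\tau)\ge-\varepsilon_0$ implies $r(x,t)^2\ge\varepsilon_0\tau$. The variance of $f$ with respect to $\nu_{x,t;s}$ is bounded in terms of a lower bound for $\tau R_{g(s)}$ \cite[Theorem 10.2, Proposition 5.13]{Bam1}.
\item[(H4)] In $\K(\Lambda)$, the initial logarithmic Sobolev inequality and Perelman's monotonicity \cite{Per} give $\N\ge-C(\Lambda)$. Hence these flows are uniformly noncollapsed at scales at most $1$, and $\nu_{x,t;s}$ has density at most $C(\Lambda)\tau^{-2}$ \cite[Theorems 6.1, 7.1]{Bam1}.
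\item[(H5)] (Pseudolocality.) If $B_{g(t)}(x,\rho)$ has $|\Rm|\le\rho^{-2}$ and volume at least $\kappa\rho^4$, then $|\Rm|\le(\varepsilon\rho)^{-2}$ at $(x,t')$ whenever $|t'-t|\le(\varepsilon\rho)^2$, with $\varepsilon=\varepsilon(\kappa)$. For $t'<t$ the flow should be defined on $[t-\rho^2,t]$. See \cite{Lu2} and \cite[Theorem 2.47]{Bam3}.
\item[(H6)] If $r(x,t')^2\ge c(T-t')$ for all $t'\in[s,t]$, then $d_{W_1}^{g(s)}(\nu_{x,t;s},\delta_x)\le C(c)\sqrt{T-s}$. To see this, go backward from $t$ in steps of length $c(T-t')$. Each step contributes at most $C\sqrt{T-t'}$ by \cite[Proposition 9.5]{Bam1}, and (H1) lets us sum this geometric series.
\end{itemize}

A \emph{kernel based at time $T$} is a conjugate heat flow $\mu=(\mu_t)_{t<T}$ of probability measures with variance at most $H(T-t)$. It is a limit of ordinary kernels \cite[Section 2.6]{Bam3}. Its entropy $\N_\mu$ is defined as above, and $\N_\mu(0)=\lim_{\tau\searrow0}\N_\mu(\tau)$.

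\subsubsection{Orbifold shrinkers}

The following combines \cite[Theorems 2.5, 2.18, 2.37, 2.46]{Bam3}; see \cite[Theorem 2.8]{CHM} for the complex structure.

\begin{theorem}\label{bamler}
Let $g_i$ be flows on $M_i\times[-A_i,0)$ with $A_i\to\infty$. Let $\mu^i$ be kernels based at time $0$ such that $\N_{\mu^i}(\tau)\to W>-\infty$ for every $\tau>0$. Then a subsequence converges to a complete connected orbifold K\"ahler-Ricci shrinker $(X,h,J,f)$ with isolated singularities, $R_h\ge0$ and $f$ proper. More precisely, let $h(t)$ be its flow, with $h(-1)=h$. There are embeddings $\psi_i:U_i\to M_i$ of an exhaustion of $X_\reg$ such that
\[
\psi_i^*g_i(t)\to h(t),\qquad\psi_i^*J_i\to J,\qquad\psi_i^*\mu^i_t\to\mu^\infty_t
\]
in $C^\infty_{\mathrm{loc}}(X_\reg\times(-\infty,0))$, where the $\mu^\infty_t$ are probability measures with positive density. Moreover:
\begin{enumerate}
\item[(a)] $e^W$ is the Gaussian density $\Theta(X)$, and $\Theta(X)\le1/2$ if $X$ is singular.
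\item[(b)] Given a compact subset of $X_\reg\times(-\infty,0)$, for large $i$ its points with $d_{h(t)}(x,X_\sing)\le1/2$ satisfy $r_{g_i}(\psi_i(x),t)\le1$.
\end{enumerate}
\end{theorem}

For (a), the entropy based at a singular point with group $\Gamma$ decreases from $-\log|\Gamma|$ to $W$; see \cite[Theorems 2.10, 2.11]{Bam3} and \cite{CCHZ}. Statement (b) holds because noncollapsed balls of bounded curvature have smooth limits.

The hypothesis on the entropy is arranged by \emph{scale selection}. Suppose that $\N_{\mu^i}(A_i)$ is bounded below and $A_i\to\infty$. By Helly's theorem, a subsequence of the monotone functions $\N_{\mu^i}$ converges pointwise. Let $W$ be the value at infinity of the limit. If $\lambda_i\to\infty$ slowly enough, then $\lambda_i=o(A_i)$ and $\N_{\mu^i}(\lambda_i\tau)\to W$ for all $\tau$.

Normalize $f$ by $R_h+|\nabla f|^2=2f$, let $f_t$ be the potential of $h(t)$, and put $u=|t|f_t$. The soliton identities become
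\begin{equation}\label{soliton}
\Box u=-2,\qquad|\nabla u|^2=2u-t^2R_{h(t)},\qquad\nabla^2u=h(t)-|t|\Ric.
\end{equation}
Fix a cutoff $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\begin{equation}\label{cutoff}
|\Box\zeta(u/b)|\le C/b\qquad(b>0).
\end{equation}

\subsection{Smooth shrinkers}\label{smooth}

By \cite[Theorem 1.1]{LW}, a complete smooth K\"ahler-Ricci shrinker surface is flat $\C^2$, a del Pezzo surface, or one of the three models in the introduction. In particular, \emph{every nonflat one contains a test curve}.

The three noncompact models are toric. Integrating over the moment polyhedron, their densities $\Theta=(2\pi)^{-2}\int e^{-f}$ are the minima over $b>0$ of
\[
\frac{2e^{b-2}}{b}\quad\text{(cylinder)},\qquad\frac{(1+b)e^{b-2}}{b^2}\quad\text{(FIK)},\qquad\frac{e^{2b}-e^b}{e^2b^2}\quad\text{(BCCD)};
\]
cf.\ \cite{CCD}. These are approximately $0.736$, $0.672$ and $0.562$. The smallest is at least $3/(2e)$, since $e^{2b}-e^b\ge be^{3b/2}$. Thus \emph{every smooth noncompact shrinker surface has $\Theta>0.55$}.

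\section{The smoothness of tangent shrinkers}

\subsection{A symplectic obstruction to orbifold points}

Let $S$ be $\PP^1\times\PP^1$ or its blowup at $(0,0)$, and let $F_\infty=\{z_1=\infty\}\subset S$.

\begin{lemma}\label{obstruction}
Let $B$ be a neighborhood of an isolated singular point $o$ in a K\"ahler orbifold surface $(X,\omega)$. There are no K\"ahler forms $\omega_i$ on $S$ and embeddings $\psi_i$ of an exhaustion of $B\setminus\{o\}$ into $S\setminus F_\infty$ such that $\psi_i^*\omega_i\to\omega$ locally smoothly.
\end{lemma}
\begin{proof}
Suppose they exist. Let $N$ be the minimal resolution of a small closed quotient ball about $o$. Its exceptional divisor is a nonempty negative definite tree of smooth rational curves $E_1,\dots,E_\ell$, with $E_\alpha^2=-b_\alpha\le-2$. Numerically $K_N=\sum d_\alpha E_\alpha$ with $d_\alpha>-1$. Put $b=\sum(b_\alpha-2)$ and $D=\sum E_\alpha$. Adjunction gives
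\begin{equation}\label{tree}
K_N^2=\sum d_\alpha(b_\alpha-2)\ge-b,\qquad D^2=-b-2,\qquad c_1\cdot D=D^2+2.
\end{equation}

There is a K\"ahler form on $N$ equal to $\omega$ on a collar of $\partial N$: make a local potential constant near $o$, and add a small multiple of a compactly supported curvature form of a relatively ample exceptional divisor. The collar has no second real cohomology, so there $\psi_i^*\omega_i-\omega=d\gamma_i$ with $\gamma_i\to0$ smoothly. Fix a large $i$ and cut off $\gamma_i$. We obtain a symplectic form on $N$ which is K\"ahler near $D$ and equals $\psi_i^*\omega_i$ near $\partial N$.

Since $S$ is simply connected, $\psi_i(\partial N)$ divides it into two parts. Let $W$ be the part containing the image of the collar, and $W'$ the other. Then $\widehat S=W'\cup N$ is a closed symplectic manifold, with form $\widehat\omega$. As $\partial N$ is a rational homology sphere, the real intersection forms of $S$ and $\widehat S$ split orthogonally along it. Now $\widehat\omega^2>0$ and $N$ is negative definite, so $b_+(W')\ge1$. Since $b_+(S)=1$, the part $W$ is negative definite. Therefore $F_\infty\subset W'$, and
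\begin{equation}\label{chern}
c_1(\widehat S)^2=c_1(S)^2-c_1(W)^2+K_N^2\ge7-b.
\end{equation}

A closed symplectic four-manifold containing an embedded symplectic sphere $F$ of square zero has a symplectic Lefschetz fibration with fiber $F$ and one critical point in each singular fiber \cite{McD}, \cite[Theorem D]{Wen}. Apply this to $F=F_\infty\subset\widehat S$. The singular fibers are pairs of symplectic $(-1)$-spheres, in classes $e_j$ and $F-e_j$, $1\le j\le m$. Thus $\widehat S$ is an $m$-fold blowup of a sphere bundle, and $c_1(\widehat S)^2\le8-m$. By \eqref{chern},
\[
m\le b+1.
\]

Since $D\cdot F=0$, we can write $D=nF+\sum n_je_j$ with integer coefficients. The last identity in \eqref{tree} reads $2n+\sum n_j=2-\sum n_j^2$. With $\lambda_j=\widehat\omega(e_j)/\widehat\omega(F)\in(0,1)$, it follows that
\[
0<\frac{2\widehat\omega(D)}{\widehat\omega(F)}=2-\sum n_j(n_j+1-2\lambda_j)\le2-\sum|n_j|(|n_j|-1).
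\]
So $|n_j|\le1$ for all $j$, and $b+2=-D^2=\sum n_j^2\le m$. This is a contradiction.
\end{proof}

Call $Z\subset M$ \emph{standard} if it is a point, a null $(-1)$-curve, or a fiber of the map $p$ in Lemma \ref{ruling}.

\begin{lemma}\label{extension}
A standard set has a neighborhood which embeds holomorphically in $S\setminus F_\infty$, for one of the two surfaces $S$, in such a way that each $\omega(t)$, $t<T$, extends to a K\"ahler form on $S$.
\end{lemma}
\begin{proof}
Take $k=1$ if $Z$ is a fiber and $k=2$ otherwise. Let $\pi:S\to(\PP^1)^k$ be the natural map and $\sigma=\sum_{j\le k}\log(1+|z_j|^2)$. For small $\varepsilon$, a neighborhood of $Z$ is biholomorphic to $V=\pi^{-1}\{\sigma<5\varepsilon\}$. Choose a K\"ahler form $\chi\in2\pi(T-t)c_1(S)$. The group $H_2(V)$ is generated by null curves and $H^1(V,\mathcal O)=0$, so $\omega(t)=\chi+\ddb\varphi$ on $V$.

Let $\theta(\sigma)$ be a cutoff equal to $1$ for $\sigma\le3\varepsilon$ and to $0$ for $\sigma\ge4\varepsilon$. The form $\chi+\ddb(\theta\varphi)$ is K\"ahler outside $\{3\varepsilon\le\sigma\le4\varepsilon\}$. On that set $\pi$ is a submersion and the form is positive on $\ker d\pi$. Let $\gamma$ be convex, constant on $[0,\varepsilon]$, with $\gamma'=1$ on $[2\varepsilon,\infty)$. Adding a large multiple of $\pi^*\ddb\gamma(\sigma)$ gives a K\"ahler form on $S$ equal to $\omega(t)$ on $\{\sigma<\varepsilon\}$.
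\end{proof}

\subsection{Tangent flows on a noncompact surface}\label{tangent}

In this subsection and in Proposition \ref{localize}, $g\in\K(\Lambda)$, $M$ is noncompact, and $\mu$ is a kernel based at time $T$. Let $\tau_i\searrow0$, $t_i=T-\tau_i$ and $g_i(t)=\tau_i^{-1}g(T+\tau_it)$. Let $X$ and $\psi_i$ be given by Theorem \ref{bamler}, with $W=\N_\mu(0)$. We write $\nu^i$ and $r_i$ for the kernels and the curvature radius of $g_i$. For $\phi\in C_c^\infty(X_\reg)$, we extend $\phi\circ\psi_i^{-1}$ to $M$ by zero.

\begin{lemma}\label{kernels}
Let $y_i\in M$. Along a subsequence, $\psi_i^*\nu^i_{y_i,-1;s}$ converges smoothly on $X_\reg\times(-\infty,-1)$ to measures $\nu_s$ of density at most $C|s+1|^{-2}$, and:
\begin{enumerate}
\item $\frac d{ds}\int\phi\,d\nu_s=\int\Box\phi\,d\nu_s$ for orbifold-smooth $\phi$ with compact spatial support;
\item $\lim_{s\nearrow-1}\int\phi\,d\nu_s=\lim_i\phi\circ\psi_i^{-1}(y_i)$ for $\phi\in C_c^\infty(X_\reg)$;
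\item either all $\nu_s$ vanish or all are probability measures.
\end{enumerate}
\end{lemma}
\begin{proof}
Convergence follows from (H4) and parabolic estimates. For $\phi$ supported in $X_\reg$, statements (1) and (2) are limits of the integrated identity (1) on $M$. A cutoff at distance $\varepsilon$ from a singular point has Laplacian $O(\varepsilon^{-2})$ on a set of volume $O(\varepsilon^4)$. The density bound therefore gives (1) in general.

By (1) and \eqref{cutoff}, the mass $\nu_s(X)$ is constant. Suppose it is positive. Then there is a small ball about some $x_0\in X_\reg$ whose image has definite measure for both $\nu^i_{y_i,-1;-2}$ and $\mu^i_{-2}$. By the variance bound, the first measure has mass at most $C\rho^{-2}$ outside $B_i=B_{g_i(-2)}(\psi_i(x_0),\rho)$.

For a compact domain $K\subset X_\reg$, let $v_i$ solve the heat equation from time $-3$, with the indicator of $M\setminus\psi_i(K)$ as initial value. Then $\int v_i\,d\mu^i_{-2}\to\mu^\infty_{-3}(X\setminus K)$. Given $\rho$, this and (H2) make $v_i(\cdot,-2)$ arbitrarily small on $B_i$, once $K$ and then $i$ are large. Hence
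\[
\nu^i_{y_i,-1;-3}(M\setminus\psi_i(K))=\int v_i\,d\nu^i_{y_i,-1;-2}
\]
can be made arbitrarily small. Thus $\nu_{-3}(X)=1$.
\end{proof}

The next lemma shows that no end of $M$ is hidden in a singular point of $X$.

\begin{lemma}\label{filling}
Let $K\subset X$ be a compact domain with smooth boundary whose interior contains $X_\sing$. For large $i$ there is a compact domain $K_i\subset M$ with boundary $\psi_i(\partial K)$. For each compact $L\subset X_\reg$ and large $i$, it satisfies $K_i\cap\psi_i(L)=\psi_i(K\cap L)$. In particular, $X$ is noncompact.
\end{lemma}
\begin{proof}
Take open two-sided collars $A\Subset A'\Subset X_\reg$ of $\partial K$. Let $0\le\chi\le1$ be smooth and equal to the indicator of $K$ outside $A$. Choose $\delta\in(0,1)$ with $\delta|\Box\chi|\le1/8$ on $[-2,-1]$. Cut off $\chi$ near $X_\sing$ to get $\chi'\in C_c^\infty(X_\reg)$. By the density bound we can arrange $\int|\chi-\chi'|\,d\nu_{-1-\delta}\le1/8$ for all limits $\nu$ in Lemma \ref{kernels}. Define
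\[
v_i(y)=\int\chi'\circ\psi_i^{-1}\,d\nu^i_{y,-1;-1-\delta}.
\]
This function tends to zero at infinity in $M$. For any sequence $y_i$ as in Lemma \ref{kernels}, $\lim v_i(y_i)$ is within $1/4$ of $m=\lim_{s\nearrow-1}\int\chi\,d\nu_s$.

If $\psi_i^{-1}(y_i)\to x\in X_\reg$, then $\nu_s\to\delta_x$ and $m=\chi(x)$. If $y_i\notin\psi_i(A')$, then $\nu_s(A)\to0$. Points outside $K\cup A$ have balls of a definite radius contained in $X\setminus K\subset X_\reg$, so the variance bound yields
\[
\nu_s(K)\,\nu_s\big(X\setminus(K\cup A)\big)\le C|s+1|.
\]
With Lemma \ref{kernels}(3), this forces $m\in\{0,1\}$.

Consequently, for large $i$, we have $v_i\ne1/2$ outside $\psi_i(A')$. Also $v_i>1/2$ on the inner boundary of $\psi_i(A')$, and $v_i<1/2$ on its outer boundary. The set
\[
K_i=\big(\{v_i\ge1/2\}\setminus\psi_i(A')\big)\cup\psi_i(K\cap\overline{A'})
\]
has the required properties. If $X$ were compact, $K=X$ would give a compact component of $M$.
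\end{proof}

\begin{lemma}\label{end}
Suppose that $M$ has no null test curve of square zero. For every $A$ there is $b$ such that $\liminf_ir_i(\psi_i(x),-1)\ge A$ for all $x\in X_\reg$ with $f(x)\ge b$.
\end{lemma}
\begin{proof}
Otherwise there are $x_j\in X_\reg$ with $2b_j:=f(x_j)\to\infty$ such that, for each $j$, $r_i(\psi_i(x_j),-1)<A$ for infinitely many $i$. Along these $i$, apply Lemma \ref{kernels} to the points $\psi_i(x_j)$. We obtain probability measures $\nu_{j,s}$ tending to $\delta_{x_j}$. By \eqref{cutoff},
\[
\nu_{j,s}\{u\le b_j\}\le Cb_j^{-1/2}\qquad\text{for }s\in I_j:=[-b_j^{1/2},-2].
\]
Choose compact sets $L_j\subset X_\reg$ with $\nu_{j,s}(L_j)\ge1-1/j$ for $s\in I_j$. Let $L_j'$ consist of $L_j$ and all $x$ such that $d_{h(s)}(x,L_j)\le b_j$ and $d_{h(s)}(x,X_\sing)\ge1/4$ for some $s\in I_j$. Now choose $i=i(j)$ so large that, with $y_j=\psi_i(x_j)$:
\begin{itemize}
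\item $b_j\tau_i\to0$ and $r_i(y_j,-1)<A$;
\item on $L_j'\times I_j$, the metric $\psi_i^*g_i$ is $b_j^{-1}$-close to $h$ in $C^2$, and Theorem \ref{bamler}(b) holds;
\item $\nu^i_{y_j,-1;s}\big(\psi_i(L_j\cap\{u>b_j\})\big)\to1$ uniformly for $s\in I_j$.
\end{itemize}

Apply scale selection at $(y_j,-1)$, with $\lambda_j\to\infty$ and $\lambda_j=o(b_j^{1/2})$. We get a shrinker $Y$ and convergence maps $\varphi_j$, and $\Theta(Y)<1$ by (H3). Put $s_j=-1-\lambda_j$ and let $L\subset Y_\reg$ be a compact connected domain. At time $s_j$ the set $\varphi_j(L)$ has definite kernel measure, so it contains a point $\psi_i(p_j)$ with $p_j\in L_j$ and $u(p_j,s_j)>b_j$. Its intrinsic diameter is $O(\lambda_j^{1/2})$, and $r_i\ge c\lambda_j^{1/2}>1$ on it. So a path in $\varphi_j(L)$ from $\psi_i(p_j)$, lifted by $\psi_i$, cannot come within distance $1/2$ of $X_\sing$. It follows that $\varphi_j(L)\subset\psi_i(L_j')$.

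On the preimage of $\varphi_j(L)$ we thus have $|\Rm(h(s_j))|\le C/\lambda_j$. By \eqref{soliton}, $|\nabla^2u|\le C$ there, and $|\nabla u|^2(p_j)\ge b_j$. The field $\nabla u/|\nabla u|(p_j)$ therefore has covariant derivative $O(b_j^{-1/2})=o(\lambda_j^{-1/2})$. After rescaling and exhausting $Y_\reg$, these fields subconverge to a parallel unit vector field on $Y_\reg$.

At a singular point this field would give a nonzero vector fixed by the isotropy group, which acts freely on $S^3$. Hence $Y$ is smooth. Being nonflat with a parallel vector field, it is the cylinder by Section \ref{smooth}. By (P), $M$ contains test curves $F_j$ of square zero with $|F_j|_T\le C\lambda_j\tau_i\to0$. They are homologous by Lemma \ref{ruling}, hence null. This contradicts the hypothesis.
\end{proof}

\subsection{Localization and removal of singularities}

\begin{proposition}\label{localize}
After passing to a subsequence, there is a standard set $Z$ such that, for every compact $K\subset X_\reg$, each neighborhood of $Z$ contains $\psi_i(K)$ for large $i$.
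\end{proposition}
\begin{proof}
We may take $K$ to be a connected domain. At time $t_i$, the set $\psi_i(K)$ has intrinsic diameter $O(\sqrt{\tau_i})$ and definite $\mu_{t_i}$-measure. The variance bound gives
\begin{equation}\label{near}
d_{W_1}^{g(t_i)}(\delta_y,\mu_{t_i})\le C_K\sqrt{\tau_i}\qquad(y\in\psi_i(K)).
\end{equation}

\emph{Case 1: there is a null test curve $F$ of square zero.} Let $p:M\to\Sigma$ be as in Lemma \ref{ruling}. It suffices to show that the sets $p(\psi_i(K))$ stay in a compact subset of $\Sigma$ and that $|dp|_{g(t_i)}$ is bounded on $\psi_i(K)$.

Suppose that $w\ge0$ satisfies $\Box w\le C$ and grows at most exponentially on compact time intervals. The maximum principle gives $w(y,t_i)\le\int w(\cdot,0)\,d\nu_{y,t_i;0}+CT$. By \eqref{near} and (H1), these measures have uniform Gaussian tails about a fixed point when $y\in\psi_i(K)$. Therefore
\begin{equation}\label{subsolution}
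\limsup_i\ \sup_{\psi_i(K)}w(\cdot,t_i)<\infty.
\end{equation}

Suppose first that $\Sigma$ has a complete hyperbolic metric $\eta$. Then $\operatorname{tr}_{\omega(t)}p^*\eta$ is bounded on compact time intervals by Yau's Schwarz lemma. It is a subsolution of the heat equation, so it is uniformly bounded. Choose a proper function $\phi\ge0$ on $\Sigma$ with bounded gradient and Laplacian \cite[Chapter I]{SY}. Then \eqref{subsolution} for $w=\phi\circ p$ finishes the argument.

Otherwise $\Sigma$ is $\C$ or $\C^*$. Regard $p$ as a function and put $w=\log(1+|p|^2)$. It is plurisubharmonic, and $\int_M\ddb w\wedge\omega(0)=2\pi|F|_0<\infty$. Work with $g(0)$, and fix $\delta$ small in terms of $\Lambda$. On $B=B(x,4\delta)$, let $w'\ge w$ be harmonic with the same boundary values as $w$. Integration against $16\delta^2-d(x,\cdot)^2$ gives $\int_B(w'-w)\le C\int_B\Delta w\le C$. The Harnack inequality for $w'$ then yields
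\[
\sup_{B(x,2\delta)}w\le C\Big(1+\sup_{B(x,\delta)}w\Big),
\]
uniformly in $x$. So $w$ grows at most exponentially. By the gradient estimate for harmonic functions, so does $\log(1+|\partial p|^2_{g(t)})$, which is a subsolution by the Bochner formula. Apply \eqref{subsolution} to both functions, and also to $\log(1+|p|^{-2})$ if $\Sigma=\C^*$.

\emph{Case 2: there is no such curve.} By Lemma \ref{end} and Theorem \ref{bamler}(b), $X_\sing$ is finite and $|\Rm(h)|\to0$ at infinity. Fix $b$ large. Then $\{f\ge b\}$ is regular and contains no critical point of $f$, and $h/2\le\nabla^2f\le2h$ there. By Lemma \ref{end} and (H5), for large $i$,
\begin{equation}\label{collar}
\tfrac12g_i(-1)\le g_i(t)\le2g_i(-1)\quad\text{on }\psi_i\{b\le f\le4b\}\times[-1,0).
\end{equation}
Let $\Omega_i\Subset\Omega_i^+$ be the interiors of the domains that Lemma \ref{filling} assigns to $\{f\le3b\}$ and $\{f\le4b\}$. They are strictly pseudoconvex. They are connected, because $X$ retracts onto these sublevel sets and $M$ has no compact component. Hence $\partial\Omega_i$ is connected \cite{KR}, and $\Omega_i$ contains finitely many irreducible compact curves \cite{Gra}. Discard small indices, and fix an index $j$ for which this number is smallest.

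Let $\chi$ equal $\zeta(f/b)\circ\psi_j^{-1}$ on $\psi_j\{b\le f\le3b\}$, equal $1$ on the rest of $\Omega_j$, and vanish elsewhere. The Laplacian of a K\"ahler metric is a trace of $\ddb$, so \eqref{collar} gives $|\Box\chi|\le C/b$ for the flow $g_j$ on $[-1,0)$. As $b$ is large, $\int\chi\,d\mu_t\ge1/2$ for all $t\in[t_j,T)$. By \eqref{collar}, the support of $\chi$ stays a definite distance from $M\setminus\Omega_j$. Thus \eqref{near} implies $\psi_i(K)\subset\Omega_j$ for large $i$. In particular $\partial\Omega_i\subset\Omega_j$. Since $M\setminus\Omega_j$ is connected and noncompact, $\Omega_i\subset\Omega_j$.

By \cite{Gra}, there is a proper holomorphic map $G:\Omega_j^+\to\C^N$ whose nonempty fibers are points or connected negative definite curves. These curves lie in $\Omega_j$, because $f\circ\psi_j^{-1}$ is strictly plurisubharmonic on the collar in \eqref{collar}. The subsolution $|\partial G|^2_{g(t)}$ is bounded on $\partial\Omega_j\times[t_j,T)$, hence on $\Omega_j\times[t_j,T)$. So the diameter of $G(\psi_i(K))$ tends to zero. By the maximum modulus principle, so does that of $G(\Omega_i)$. Along a subsequence, $\psi_i(K)$ and $\overline\Omega_i$ therefore enter every neighborhood of one fiber $Z$ of $G$.

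If $Z$ is a point, we are done. Otherwise the choice of $j$ gives $Z\subset\Omega_i$ for large $i$. Put $\omega_i=\tau_i^{-1}\omega(t_i)$. Let $D_i$ be the real divisor supported on $Z$ with $D_i\cdot E=\int_E\omega_i$ for every component $E$ of $Z$. Let $\theta_i$ be a closed form dual to $D_i$ with compact support in $\Omega_i$. On a fixed neighborhood retracting onto $Z$ we have $\omega_i=\theta_i+d\beta_i$. Stokes' theorem gives, as in \cite[Section 3.2]{XZ2},
\[
0<\int_{\Omega_i}\omega_i^2=D_i^2+\int_{\partial\Omega_i}\beta_i\wedge d\beta_i.
\]
The last integral is the same for all primitives of $\omega_i|_{\partial\Omega_i}$. These exact forms converge after pullback to $\{f=3b\}$, so they have bounded primitives. Hence $-D_i^2\le C$. By negative definiteness $D_i$ is bounded, so $|E|_{t_i}=O(\tau_i)$. Every component of $Z$ is thus null, and is a $(-1)$-curve by adjunction. Two such curves cannot meet in a negative definite configuration. So $Z$ is a single null $(-1)$-curve.
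\end{proof}

\begin{theorem}\label{density}
Let $g\in\K(\Lambda)$ be a flow which is not extinct at $T$. Then every kernel $\mu$ based at time $T$ satisfies $\N_\mu(0)>\log0.55$.
\end{theorem}
\begin{proof}
By Section \ref{smooth}, it is enough to show that a tangent shrinker $X$ at $\mu$ is smooth and noncompact. For compact $M$, smoothness follows from the Type I bound of \cite{CHM,XZ2,CCHZ}, and noncompactness from (E). For noncompact $M$, Lemma \ref{filling} shows that $X$ is noncompact. If $X$ had a singular point, Proposition \ref{localize} and Lemma \ref{extension} would provide the embeddings forbidden by Lemma \ref{obstruction}.
\end{proof}

\section{The Type I estimate}

\subsection{Curvature bounds from entropy}

\begin{lemma}\label{gap}
There is an absolute constant $c_*>0$ such that, for any flow defined on $[t-\tau,t]$,
\[
\N_{x,t}(\tau)\ge\log0.55\quad\Longrightarrow\quad r(x,t)^2\ge c_*\min\{\tau,a(t)\}.
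\]
\end{lemma}
\begin{proof}
Otherwise, after rescaling, there are counterexamples with $r(x_i,0)=1$ and $A_i=\min\{\tau_i,a_i(0)\}\to\infty$. Scale selection gives $\lambda_i\to\infty$, $\lambda_i=o(A_i)$, and a shrinker $X$. By the hypothesis and (H3), $0.55\le\Theta(X)<1$. So $X$ is smooth by Theorem \ref{bamler}(a), and it is nonflat. It therefore contains a test curve. By (P), $a_i(0)\le a_i(-\lambda_i)\le C\lambda_i$, a contradiction.
\end{proof}

\begin{proposition}\label{sequence}
Suppose that pointed flows $(M_i,g_i,z_i)$ converge smoothly on $(0,T_*)$ to a flow $g$ whose time slices have bounded geometry and which is not extinct at $T_*$. Let $x_i\in M_i$ and $t_i\to T_*$, and suppose that $d_{W_1}(\nu_{x_i,t_i;T_*/2},\delta_{z_i})$ is bounded. Then there is $\tau>0$ such that, along a subsequence,
\[
r(x_i,t_i)^2\ge c_*\min\{\tau,a_i(t_i)\}.
\]
\end{proposition}
\begin{proof}
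By local parabolic estimates, the kernels $\nu_{x_i,t_i}$ subconverge smoothly to a nonnegative solution $\mu$ of the conjugate heat equation of $g$, of mass at most $1$. The mass at time $T_*/2$ is $1$ by hypothesis. It is constant in time because $g$ has bounded curvature on compact time intervals. The variance bound passes to the limit, so $\mu$ is a kernel based at time $T_*$.

Theorem \ref{density}, applied to $g$ from time $T_*/2$, gives $s<T_*$ with $\N_\mu(T_*-s)>\log0.55$. The potentials of $\nu_{x_i,t_i;s}$ converge locally smoothly. Since $R_{g_i(s)}\ge-C/s$, their variances are bounded by (H3), so they are uniformly integrable. Hence $\N_{x_i,t_i}(t_i-s)\to\N_\mu(T_*-s)$, and Lemma \ref{gap} applies.
\end{proof}

\subsection{The global estimate}

\begin{proposition}\label{global}
Every flow in $\K(\Lambda)$ satisfies $|\Rm(g(t))|\le C(\Lambda)\max\{1,a(t)^{-1}\}$. If $M$ is not a del Pezzo surface, then $|\Rm(g(t))|\le\max\{C(\Lambda),(c_*a(t))^{-1}\}$.
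\end{proposition}
\begin{proof}
\emph{Step 1.} Suppose that $g_i\in\K(\Lambda)$ and
\begin{equation}\label{bad}
|\Rm|(x_i,t_i)\to\infty,\qquad|\Rm|(x_i,t_i)>(c_*a_i(t_i))^{-1}.
\end{equation}
We claim that a subsequence converges on $(0,T_*)$, where $T_*=\lim t_i$, to a flow which is extinct at $T_*$.

Pass to a subsequence such that $t_i\to t_\infty$ and $m(t)=\lim_i\sup_{M_i\times[0,t]}|\Rm|\in[0,\infty]$ exists for all rational $t<t_\infty$. Let $T_*$ be the supremum of those $t$ with $m(t)<\infty$. It is positive by the doubling time estimate. If $T_*=t_\infty$, put $(x_i',t_i')=(x_i,t_i)$. Otherwise choose $t_i'\to T_*$ and $x_i'$ with $|\Rm|(x_i',t_i')\to\infty$. These points also satisfy \eqref{bad}, by \eqref{area}.

Let $z_i$ be a center of $\nu_{x_i',t_i';T_*/2}$. By Hamilton's compactness theorem, $(M_i,g_i,z_i)$ subconverges on $(0,T_*)$. By Proposition \ref{sequence} and \eqref{bad}, the limit is extinct at $T_*$. It contains a null test curve, so (P) and \eqref{area} give $t_\infty\le T_*$. This proves the claim.

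Small deformations of del Pezzo surfaces are del Pezzo, so the claim implies the second assertion.

\emph{Step 2.} Suppose that the first assertion fails, so that $|\Rm|(x_i,t_i)\min\{1,a_i(t_i)\}\to\infty$. Let $(M,g)$ be the extinct limit from Step 1. For a flow on a del Pezzo surface put
\[
v(t)=([\omega(t)]^2)^{1/2},\qquad q(t)=v(t)\sup|\Rm(g(t))|.
\]
The Hodge index theorem gives $v'\le-2\pi$. Test curves generate the cone of curves, so $[\omega(t)]-2\pi sc_1$ is K\"ahler for $0\le s<a(t)/(6\pi)$. These two facts imply
\begin{equation}\label{delpezzo}
2\pi(T-t)\le v(t),\qquad a(t)\le3v(t).
\end{equation}

The quantity $q$ is scale invariant. For $g$ it tends to its value $q_*$ on the shrinker of $M$. Fix $s_0<T_*$ with $q<\frac32q_*$ on $[s_0,T_*)$. By \eqref{delpezzo}, $q_i(t_i)\to\infty$. So there is a first time $s_i\in(s_0,t_i)$ with $q_i(s_i)=2q_*$. We have $s_i\to T_*$ and $\delta_i:=v_i(s_i)\to0$. Set
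\[
\widehat g_i(t)=\delta_i^{-1}g_i(s_i+\delta_it).
\]
Since $v_i$ is decreasing, these flows have $|\Rm|\le2q_*$ on intervals exhausting $(-\infty,0]$. By (H4) and \eqref{delpezzo}, their restrictions to $t\ge0$ lie in a fixed class $\K(\Lambda')$. The product $|\Rm|\,a$ is scale invariant and $\widehat a_i\le3$ for $t\ge0$, so the rescaled points still satisfy \eqref{bad}. By Step 1, the $\widehat g_i$ subconverge to a flow $(\widehat M,\widehat g)$ on $(-\infty,\widehat T)$, $\widehat T>0$, which is extinct at $\widehat T$. It has $\widehat q(0)=2q_*$.

The del Pezzo surfaces $M$ and $\widehat M$ are both limits of the complex surfaces $M_i$, and this forces $M\cong\widehat M$. In degree at least five, the diffeomorphism type determines the surface. In degree $d\le4$, choose $9-d$ disjoint $(-1)$-curves in $M$ and deform them to $M_i$. Every $(-1)$-curve of $M_i$ comes from one of $\widehat M$, since their number depends only on $d$. So the chosen curves also subconverge in $\widehat M$. Contracting them gives ordered configurations of points in general position in $\PP^2$. Once the first four points are normalized, the configurations of $M_i$ converge both to that of $M$ and to that of $\widehat M$. These therefore agree.

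Let $\boldsymbol\mu$ be Perelman's entropy, and $\boldsymbol\mu_*$ its value on the shrinker of $M$. Both $\boldsymbol\mu(g(s),T_*-s)$ and $\boldsymbol\mu(\widehat g(t),\widehat T-t)$ are nondecreasing with limit $\boldsymbol\mu_*$. Apply monotonicity to $g_i$ with reference time $s_i+\delta_i\widehat T\to T_*$, and let $i\to\infty$. This gives
\[
\boldsymbol\mu(\widehat g(t),\widehat T-t)\ge\boldsymbol\mu(g(s),T_*-s)\qquad(t<\widehat T,\ 0<s<T_*).
\]
So the left side is identically $\boldsymbol\mu_*$, and $\widehat g$ is the shrinker on $\widehat M\cong M$. Hence $\widehat q(0)=q_*$, a contradiction.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose there are counterexamples with $R_i\to\infty$, $T_i\to T_\infty$ and $(T_i-t_i)|\Rm|(x_i,t_i)\to\infty$. By (H5), $T_\infty>0$. Pass to a subsequence such that
\[
m(\rho,t)=\lim_i\ \sup_{B_{g_i(0)}(x_i,\rho)\times[0,t]}|\Rm|\in[0,\infty]
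\]
exists for all rational $\rho>0$ and $t<T_\infty$. Let $T_*$ be the supremum of those $t$ with $\sup_\rho m(\rho,t)<\infty$. Again $T_*>0$ by (H5).

The flows $(M_i,g_i,x_i)$ subconverge on $(0,T_*)$ to a flow $(M,g,x)$ whose time slices have bounded geometry. By (P) and \eqref{area}, this flow has $a(t)\ge2\pi(T_\infty-t)$. Proposition \ref{global} gives $|\Rm(g(t))|\le C/(T_\infty-t)$. If $T_*<T_\infty$, the geometry of $g$ is uniformly bounded up to $T_*$. Applying (H5) to $g_i$ shortly before $T_*$ then contradicts the definition of $T_*$. Thus $T_*=T_\infty=\lim t_i$. Moreover $M$ is noncompact. Otherwise $g_i\in\K(\Lambda)$ for large $i$, contrary to Proposition \ref{global} and \eqref{area}.

Choose $c\in(0,c_*)$ with $r(x,t)^2\ge4c(T_*-t)$ on $[T_*/2,T_*)$. For large $i$ there is a first time $s_i\in(T_*/2,t_i)$ with
\[
r(x_i,s_i)^2=c(T_i-s_i),
\]
and smooth convergence gives $s_i\to T_*$. By (H6), $d_{W_1}(\nu_{x_i,s_i;T_*/2},\delta_{x_i})$ is bounded. Proposition \ref{sequence} and \eqref{area} now give $r(x_i,s_i)^2\ge c_*(T_i-s_i)$ along a subsequence. This is a contradiction.
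\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
The bound \eqref{eq:absolute} follows from Proposition \ref{global} and \eqref{area}. For \eqref{eq:pointwise}, put
\[
\rho(x,t)=\min\Big\{1,\inf_{E\ \mathrm{test}}\big(|E|_t^{1/2}+d_{g(t)}(x,E)\big)\Big\}.
\]
This function is $1$-Lipschitz in $x$. Suppose that $\sup_{M_i}|\Rm|\rho^2\to\infty$ at times $t_i$. Choose $x_i$ where at least half of the supremum is attained. Rescale by $|\Rm|(x_i,t_i)\to\infty$ and shift $t_i$ to $0$. Then $|\Rm|\le8$ at time $0$ on balls about $x_i$ whose radii tend to infinity. Also $|\Rm|\le C/|t|$ for $t<0$ by Theorem \ref{main}.

By (H4) and (H5), a subsequence converges smoothly on $(-\infty,0]$ to a nonflat flow $N$ with entropy bounded below and $|\Rm|\le C/|t|$. Its blow-down, given by Theorem \ref{bamler}, is smooth because of this bound and nonflat by (H3). By (P), $N$ contains a test curve. By (P) again, $M_i$ contains test curves of bounded rescaled area at bounded rescaled distance from $x_i$. So $|\Rm|\rho^2$ is bounded at $(x_i,t_i)$, a contradiction.
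\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Let $\tau_i\searrow0$ and $x_i\in M$ be arbitrary. By Theorem \ref{main}, the flows $\tau_i^{-1}g(T+\tau_it)$ based at $x_i$ subconverge to an ancient flow $N$ with $|\Rm|\le C/|t|$. It is noncompact by (E). Suppose it is nonflat, and extend it to its maximal time $T_N\ge0$. Its blow-down $Y$ is one of the three noncompact models. The test curves of $Y$ persist in $N$, so $T_N<\infty$. We claim that their areas vanish at $T_N$.

If $Y$ is the cylinder or BCCD, then $M$ contains test curves $F_i$ of square zero with $|F_i|_T\to0$. They lie in finitely many homology classes, by Lemma \ref{ruling} or, for compact $M$, because $|F_i|_0$ is bounded. So they are null for large $i$, and $M$ is fibered by null curves. Compact curves not contained in fibers exist only if $M$ is compact. Their areas are then bounded below, since the limiting class is a positive multiple of the fiber class. By (P), all test curves of $N$ have area zero at time $0$, and $T_N=0$.

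Suppose $Y$ is FIK. The distance distortion estimate \cite[Lemma 8.3]{Per} gives $d_t\le d_{-1}+C\sqrt{|t|}$ on $N$ for $t\le-1$. With (H6), this shows that every compact subset of $N$ embeds in $Y$, preserving $c_1$ and intersection numbers. Two distinct test curves of $N$ would then intersect negatively. So there is only one, and the claim follows from Proposition \ref{global}.

Take $y$ on one of these curves; if $Y$ is BCCD, take the common point of the two $(-1)$-curves. Let $\mu$ be a limit of the kernels based at $(y,t)$ as $t\nearrow T_N$, and let $Y'$ be a tangent shrinker at $\mu$. Since $N$ is of Type I at $T_N$, (H6) and (D) show that the chosen curves through $y$ define homology classes in $Y'$, with the same Chern and intersection numbers. Hence $Y'$ is $Y$ or BCCD. The entropy at infinity does not depend on the kernel \cite[Corollary 5.11]{Bam1}, so $\Theta(Y')\ge\Theta(Y)$. As BCCD has the smallest density, $Y'=Y$ and $\N_\mu$ is constant. Thus $N$ is the flow of $Y$ with singular time $T_N$, and
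\begin{equation}\label{limitcurv}
\sup_N|\Rm|(\cdot,-1)=(1+T_N)^{-1}\sup_Y|\Rm|.
\end{equation}

By the above, $Y$ is FIK in case (1) and the cylinder in case (2). In case (3), the fiber through $x_i$ gives a nonzero class of square zero in $N$, so $Y$ is the cylinder or BCCD. The cylinder is a limit of BCCD at infinity \cite{BCCD}. Hence \eqref{limitcurv} gives the required upper bound in every case.

For the lower bound, choose $x_i$ on a fiber in case (2) and on a singular fiber in case (3). In case (1), Proposition \ref{global} gives $\inf_{E\ \mathrm{test}}|E|_T=0$, and we choose $x_i$ on a test curve $E_i$ with $|E_i|_T=o(\tau_i)$. By (D), the limit has $Y=X$ and $T_N=0$ in each case. Now apply \eqref{limitcurv}.
\end{proof}

\section{A collapsing orbifold singularity of Type II}

\begin{proof}[Proof of Theorem \ref{orbifold}]
Let $(\Sigma,\eta)$ be a flat elliptic curve. Blow up a point of $\Sigma\times\PP^1$, obtaining a fiber $E_1+E_2$. Then blow up two points on each $E_k$, away from the node. Denote the new curves by $C_1,C_2$ over $E_1$ and $C_3,C_4$ over $E_2$. Contract the resulting chain of two $(-3)$-curves. We get a projective orbifold $p:M\to\Sigma$ with one singular point $o$, of type $\frac18(1,3)$.

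The pullbacks of $K_M$ and $C_1$ to the resolution are $K+\frac12(E_1+E_2)$ and $C_1+\frac38E_1+\frac18E_2$. Hence $2K_M$ is Cartier, and
\begin{equation}\label{numbers}
c_1\cdot C_j=\tfrac12,\qquad C_j^2=-\tfrac58,\qquad C_1\cdot C_2=C_3\cdot C_4=\tfrac38,\qquad C_j\cdot C_k=\tfrac18\quad(j\le2<k).
\end{equation}
So $-K_M$ is $p$-ample, and $2\pi c_1+Bp^*[\eta]$ is an orbifold K\"ahler class for large $B$. The proof of the maximal existence theorem \cite{TZha} applies unchanged to orbifolds. A flow in this class thus exists on $[0,1)$ and has limiting class $Bp^*[\eta]$. The parabolic Schwarz lemma gives $p^*\eta\le C\omega(t)$.

We attach a number to the germ at $o$. Take uniformizing coordinates $(x,y)$ in which the group acts by $(\xi x,\xi^3y)$, $\xi^8=1$. The local intersection numbers of the lifted curves are at most eight times those in \eqref{numbers}. So the lifts are smooth, and those of $C_1,C_2$ are transverse to those of $C_3,C_4$. Being invariant, they have the following form, after exchanging $x$ and $y$ if necessary:
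\begin{equation}\label{branches}
y=\alpha_jx^3+\cdots\quad(j=1,2),\qquad x=\alpha_jy^3+\cdots\quad(j=3,4).
\end{equation}
Here $\alpha_1\ne\alpha_2$ and $\alpha_3\ne\alpha_4$, as the contact orders are at most three. Let $z$ be a coordinate on $\Sigma$ centered at $p(o)$. The fiber is $\sum C_j$, so $z\circ p=\beta x^2y^2+\cdots$ with $\beta\ne0$. Put
\[
I=\frac{\beta}{(\alpha_1-\alpha_2)(\alpha_3-\alpha_4)}\ne0.
\]
An equivariant change of coordinates with linear part $\operatorname{diag}(\lambda,\lambda')$ multiplies both numerator and denominator by $(\lambda\lambda')^{-2}$. Thus $I$ does not depend on $(x,y)$.

Suppose that the flow is of Type I, and let $\omega_i=\tau_i^{-1}\omega(1-\tau_i)$ with $\tau_i\searrow0$. By noncollapsing and compactness for orbifold Ricci flows \cite{Lu1,KL}, $(M,\omega_i,o)$ subconverges smoothly to a complete K\"ahler orbifold $(X,o)$ with the same single singular point. By the Schwarz estimate, compact subsets of $X$ are mapped over a small disk in $\Sigma$, where $[\omega_i]=2\pi c_1$. So compact curves in $X$ have area in $\pi\Z$.

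The curves $C_j$ pass through $o$ and have $\omega_i$-area $\pi$. By (D) and Bishop's theorem they subconverge to compact cycles through $o$ of area $\pi$, which must be reduced and irreducible. These cycles satisfy \eqref{numbers}, so they are distinct. Hence they too have the form \eqref{branches}, with $\alpha_1\ne\alpha_2$ and $\alpha_3\ne\alpha_4$.

Choose equivariant holomorphic coordinates at $o\in M$ which converge to those of $X$ under the convergence maps; use \cite[Appendix A]{CHM} and average over the group. In these coordinates the lifted curves converge with multiplicity one to smooth curves, so their Taylor coefficients converge. The denominator of $I$ therefore has a nonzero limit. But the Schwarz estimate gives $|z\circ p|\le C\sqrt{\tau_i}$ on a fixed coordinate ball, so the numerator tends to zero by Cauchy's estimate. Thus $I=0$, a contradiction.
\end{proof}

\begin{thebibliography}{CCHZ}
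\small
\bibitem[AH]{AH} N. Adaloglou, J. Hauber, \emph{Pinwheels in symplectic rational and ruled surfaces and non-squeezing of rational homology balls}, arXiv:2503.16250.
\bibitem[Ba1]{Bam1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[Ba2]{Bam2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).
\bibitem[Ba3]{Bam3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[Ba4]{Bam4} R. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.
\bibitem[BCCD]{BCCD} R. Bamler, C. Cifarelli, R. Conlon, A. Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton}, Geom. Funct. Anal. 34 (2024).
\bibitem[BM]{BM} D. Barlet, J. Magn\'usson, \emph{Cycles analytiques complexes I, II}, Soc. Math. France.
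\bibitem[BLW]{BLW} M. S. Borman, T.-J. Li, W. Wu, \emph{Spherical Lagrangians via ball packings and symplectic cutting}, Selecta Math. 20 (2014).
\bibitem[CW]{CW} X. Chen, B. Wang, \emph{The K\"ahler Ricci flow on Fano surfaces (I)}, Math. Z. 270 (2012).
\bibitem[CCD]{CCD} C. Cifarelli, R. Conlon, A. Deruelle, \emph{On finite time Type I singularities of the K\"ahler-Ricci flow on compact K\"ahler surfaces}, J. Eur. Math. Soc. 28, 463--504.
\bibitem[CCHZ]{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren, J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.
\bibitem[CHM]{CHM} R. Conlon, M. Hallgren, Z. Ma, \emph{Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2502.19804.
\bibitem[DH]{DH} P. Daskalopoulos, R. Hamilton, \emph{Geometric estimates for the logarithmic fast diffusion equation}, Comm. Anal. Geom. 12 (2004).
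\bibitem[EMT]{EMT} J. Enders, R. M\"uller, P. Topping, \emph{On type-I singularities in Ricci flow}, Comm. Anal. Geom. 19 (2011).
\bibitem[FIK]{FIK} M. Feldman, T. Ilmanen, D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. 65 (2003).
\bibitem[Fl]{Flu} H. Fluck, \emph{Diffeomorphism finiteness for non-collapsed solutions to the Ricci flow on K\"ahler surfaces}, arXiv:2611.39141.
\bibitem[Gr]{Gra} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).
\bibitem[Ha]{Ham} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem[JS]{JS} W. Jian, J. Song, \emph{Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles}, arXiv:2609.02878.
\bibitem[Kh]{Kho} T. Khodorovskiy, \emph{Bounds on embeddings of rational homology balls in symplectic 4-manifolds}, arXiv:1307.4321.
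\bibitem[KL]{KL} B. Kleiner, J. Lott, \emph{Geometrization of three-dimensional orbifolds via Ricci flow}, Ast\'erisque 365 (2014).
\bibitem[Ko]{Kod} K. Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. 85 (1963).
\bibitem[KR]{KR} J. J. Kohn, H. Rossi, \emph{On the extension of holomorphic functions from the boundary of a complex manifold}, Ann. of Math. 81 (1965).
\bibitem[LW]{LW} Y. Li, B. Wang, \emph{On K\"ahler Ricci shrinker surfaces}, Acta Math. 236 (2026).
\bibitem[LZ]{LZ} Y. Li, J. Zhang, \emph{Gromov-Hausdorff limits of noncollapsed K\"ahler-Ricci flows and the geometry of Ricci shrinkers}, arXiv:2607.25644.
\bibitem[Lu1]{Lu1} P. Lu, \emph{A compactness property for solutions of the Ricci flow on orbifolds}, Amer. J. Math. 123 (2001).
\bibitem[Lu2]{Lu2} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).
\bibitem[Mc]{McD} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
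\bibitem[Na]{Nab} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. 645 (2010).
\bibitem[OSS]{OSS} Y. Odaka, C. Spotti, S. Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics}, J. Differential Geom. 102 (2016).
\bibitem[Pe]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{Lectures on Differential Geometry}, International Press, 1994.
\bibitem[Ti]{Tian} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).
\bibitem[TZa]{TZha} G. Tian, Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem[TZu]{TZhu} G. Tian, X. Zhu, \emph{Uniqueness of K\"ahler-Ricci solitons}, Acta Math. 184 (2000); \emph{Convergence of K\"ahler-Ricci flow}, J. Amer. Math. Soc. 20 (2007).
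\bibitem[WZ]{WZ} X.-J. Wang, X. Zhu, \emph{K\"ahler-Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).
\bibitem[We]{Wen} C. Wendl, \emph{Holomorphic Curves in Low Dimensions}, Lecture Notes in Math. 2216, Springer, 2018.
\bibitem[XZ1]{XZ1} T. Xu, Z. Zhang, \emph{Finite time singularities of collapsing K\"ahler Ricci flow on ruled surfaces}, arXiv:2609.01442.
\bibitem[XZ2]{XZ2} T. Xu, Z. Zhang, \emph{Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.
\end{thebibliography}
\end{document}
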